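# Budding of constrained Willmore spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how embedded constrained Willmore spheres degenerate, at every energy level. If the energy and the Lagrange multipliers are bounded and the area is normalized, then the mean curvature is bounded and every nonflat microscopic bubble is a catenoid. The limit consists of smooth constrained Willmore spheres, joined at points where their mean curvatures add up to the spontaneous curvature. This proves the neck condition of membrane physics without any symmetry assumption. We also show that, for given area and volume, the Canham–Helfrich energy is minimized by a single, possibly branched, sphere for all but at most two values of the spontaneous curvature.

## 1 Introduction

Let $\Phi:\mathbb S^2\to\mathbb R^3$ be a smooth immersion with Gauss map $n$ and area measure $\mu$. Its shape operator $S$ is defined by $dn=-d\Phi\circ S$, and we put $H=\frac12\operatorname{tr}S$ and $K=\det S$. Embeddings are oriented so that $n$ is the inner normal. The *Willmore energy*, *area*, *algebraic volume* and *total mean curvature* are
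$$\mathcal W=\int H^2\,d\mu,\qquad \mathcal A=\int 1\,d\mu,\qquad \mathcal V=-\frac13\int\langle n,\Phi\rangle\,d\mu,\qquad \mathcal M=\int H\,d\mu .$$
A critical point of $\mathcal W+\alpha\mathcal A+\beta\mathcal V+\gamma\mathcal M$ is called a *constrained Willmore surface*. It solves
$$\Delta_gH+2H(H^2-K)-2\alpha H-\beta-\gamma K=0. \tag{1.1}$$

The main examples come from lipid vesicles. In Helfrich's model [8], a vesicle in equilibrium is a critical point of
$$\mathcal H_{c_0}=\int\Big(H-\frac{c_0}2\Big)^2d\mu=\mathcal W-c_0\mathcal M+\frac{c_0^2}4\mathcal A$$
at fixed area and volume, where $c_0$ is the *spontaneous curvature*. It therefore solves (1.1) with $\gamma=-c_0$.

Vesicles can *bud*: a neck closes and leaves two vesicles in contact [10]. Seifert, Berndl and Lipowsky [28] found numerically that the mean curvatures on the two sides of a closing neck obey the *neck condition*
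$$H_1+H_2=c_0 .$$
Fourcade, Miao, Rao, Wortis and Zia [6] derived it for surfaces of revolution by formal asymptotics. We are not aware of a rigorous proof.

Scharrer and West [27] proved that sequences of constrained Willmore surfaces with bounded energy, area, coefficients and conformal class lose no energy in necks. This extends the theorem of Bernard and Rivière [3]; see [15] for degenerating conformal classes. Their limit is a tree of bubbles which may be singular, branched, or microscopic with positive energy. For spheres they deduce compactness below $8\pi$. Their result leaves open which trees occur above that level.

For unconstrained Willmore surfaces, obstructions to bubbling were found in [16, 18]. Catenoidal necks in sequences with energy tending to $8\pi$ are analyzed in [12, 25]. Our first theorem describes the limits of embedded spheres with no energy threshold.

**Theorem 1.1 (Budding).** *Let $\Phi_k:\mathbb S^2\to\mathbb R^3$ be embeddings which solve (1.1) with coefficients $\alpha_k,\beta_k,\gamma_k$, and assume*
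$$\sup_k\Big[\mathcal W(\Phi_k)+\mathcal A(\Phi_k)+\mathcal A(\Phi_k)^{-1}+|\alpha_k|+|\beta_k|+|\gamma_k|\Big]<\infty . \tag{1.2}$$
*Then*
$$\sup_k\|H_k\|_{L^\infty}<\infty .$$
*After translating and passing to a subsequence, the coefficients converge to $\alpha,\beta,\gamma$, and there are smooth immersions $\Phi^1,\dots,\Phi^N$ of $\mathbb S^2$ which solve (1.1) and have the following properties.*

1. *For each $i$ there are diffeomorphisms $f^i_k$ and a finite set $P^i$ such that $\Phi_k\circ f^i_k\to\Phi^i$ in $C^\infty_{\rm loc}(\mathbb S^2\setminus P^i)$. Every other bubble is a plane or a catenoid. Each of $\mathcal W,\mathcal A,\mathcal V,\mathcal M$ converges to the sum of its values on $\Phi^1,\dots,\Phi^N$.*
2. *For every $p\in P^i$ there are $j\ne i$ and $q\in P^j$ with*
$$\Phi^i(p)=\Phi^j(q),\qquad n^i(p)=-n^j(q),\qquad H^i(p)+H^j(q)=-\gamma . \tag{1.3}$$
3. *If $N\ge2$, every $P^i$ is nonempty. If $N=1$, the convergence is smooth on all of $\mathbb S^2$.*

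Thus budding subject to the neck condition is the only way to lose compactness. For instance, mean convex embedded spheres with (1.2) and $\inf_k\gamma_k>0$ subconverge smoothly at any energy level. Solutions on which $H$ has a logarithmic pole, such as the biconcave discs of [22] (see also [30]), never occur in the limit.

Both topological hypotheses are needed. Möbius images of the Clifford torus, or of one of Bryant's immersed Willmore spheres [4], can be normalized to unit area and still have unbounded mean curvature. The case $N\ge2$ does occur, see Remark 7.1. We do not prove that every configuration satisfying (1.3) is a limit.

The neck condition also governs minimizers. Let $\mathcal F$ be the class of weak, possibly branched, conformal immersions of $\mathbb S^2$ with finite total curvature. Mondino and Scharrer [20] proved that the infimum of $\mathcal H_{c_0}$ in $\mathcal F$ at fixed area and volume is attained by a finite family of such spheres. The family was known to consist of a single sphere for small $|c_0|$ [20], and under energy conditions coming from Li–Yau type inequalities [24]. We remove these restrictions.

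**Theorem 1.2 (Canham–Helfrich minimizers).** *Let $c_0\in\mathbb R$ and $A_0,V_0>0$ with $36\pi V_0^2\le A_0^3$. Then*
$$\inf\{\mathcal H_{c_0}(\Phi):\ \Phi\in\mathcal F,\ \mathcal A(\Phi)=A_0,\ \mathcal V(\Phi)=V_0\} \tag{1.4}$$
*is attained by a single $\Phi\in\mathcal F$, smooth away from finitely many branch points, except possibly when there are nonzero real numbers $r_1\neq r_2$ with*
$$A_0=4\pi(r_1^2+r_2^2),\qquad V_0=\frac{4\pi}3(r_1^3+r_2^3),\qquad c_0=\frac1{r_1}+\frac1{r_2}. \tag{1.5}$$
*For given $A_0$ and $V_0$, this excludes at most two values of $c_0$. If (1.4) is not attained in $\mathcal F$, it is attained by the pair of round spheres with signed radii $r_1,r_2$.*

As in [20], self-intersections are allowed here. The proof uses them, and we make no such claim for the class of embeddings.

The microscopic bubbles in Theorem 1.1 are identified by the following result.

**Theorem 1.3.** *A complete, connected, embedded Willmore surface of genus zero in $\mathbb R^3$ with $\int|S|^2d\mu<\infty$ is a plane, a round sphere or a catenoid.*

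The compact case is due to Bryant [4] and the minimal case to López and Ros [17]. Singular Willmore spheres are usually studied through Bryant's quartic differential [14, 19]. We use a Cauchy integral instead, and the number of ends plays no role.

The paper is organized as follows. Section 2 recalls the conservation laws and the bubble-neck decomposition. Section 3 proves Theorem 1.3 in a form that applies to limits of embeddings. Sections 4 and 5 study the normalized mean curvature in neck and bubble regions. Section 6 computes the effect of opening a neck. Theorems 1.1 and 1.2 are proved in Section 7, and Appendix A derives the conservation law.

## 2 Notation and definitions

We write $S^\circ=S-H\operatorname{Id}$. In conformal coordinates the metric is $e^{2\lambda}|dz|^2$. Constants $C$ may depend on the bound (1.2), but not on $k$. We pass to subsequences without further mention.

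### 2.1 Constrained Willmore surfaces

Put $h=H+\gamma/2$. Since $|S^\circ|^2=2(H^2-K)$, equation (1.1) is equivalent to
$$\Delta_gh+|S^\circ|^2h=\gamma H^2+2\alpha H+\beta . \tag{2.1}$$
Define the $\mathbb R^3$-valued one-form
$$J=n\,dh+h\,d\Phi\circ S^\circ .$$
Let $X$ be a Killing field of $\mathbb R^3$, and let $D\subset\mathbb S^2$ be a disc with boundary $\Gamma$ and outer conormal $\nu$. Then
$$\int_\Gamma\big(\langle J(\nu),X\rangle-h\langle n,DX\,\nu\rangle\big)\,ds=\int_\Gamma\Big(\alpha+\frac\gamma2H\Big)\langle\nu,X\rangle\,ds+\beta\int_D\langle n,X\rangle\,d\mu . \tag{2.2}$$
This is a form of the conservation laws of Rivière [23] and Bernard [2]; see Appendix A.

Since $X$ is divergence free, $\Phi(D)$ may be replaced in the last integral by a cone over $\Phi(\Gamma)$. If $\Phi(\Gamma)$ has length $L$, the right-hand side of (2.2) is therefore at most
$$C\big(1+\|H\|_{L^\infty}+L\big)\,L\,\sup|X|, \tag{2.3}$$
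where the supremum is taken over the convex hull of $\Phi(\Gamma)$. Genus zero enters here, because every simple closed curve bounds a disc.

### 2.2 Bubbles and necks

Let $\Phi_k$ be as in Theorem 1.1, parametrized conformally. By the diameter bound in [29], we may assume that the images stay in a fixed ball.

We use three facts from [27]. First, $\|\nabla\lambda_k\|_{L^{2,\infty}}$ is bounded. Second, there is an $\varepsilon$-regularity theorem [27, Theorem 1.1]: on a disc where $\int|\nabla n_k|^2$ is small, the maps subconverge smoothly in the interior to a conformal immersion, after a translation and a dilation. The third is the energy quantization [27, Theorems 1.2 and 1.3, Proposition A.1], in the following form.

**Proposition 2.1.** *There is a finite tree with these properties. To each vertex $v$ belongs a sphere $\mathbb S_v$ with one marked point, called a node, for each edge at $v$. There are Möbius maps $\varphi^v_k:\mathbb S_v\to\mathbb S^2$, points $x^v_k$ and scales $\rho^v_k>0$ such that*
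$$(\Phi_k\circ\varphi^v_k-x^v_k)/\rho^v_k\to\Phi^v$$
*locally smoothly away from the nodes. The bubble $\Phi^v$ is a conformal immersion of finite total curvature.*

*Remove discs of small radius $\delta$ about the nodes. For large $k$, the images under $\varphi^v_k$ of the remaining pieces are disjoint. Their complement consists of one annulus $\Omega_k(\delta)$ for each edge, called a neck. Its modulus tends to infinity, and*
$$\lim_{\delta\to0}\limsup_{k\to\infty}\int_{\Omega_k(\delta)}|S_k|^2d\mu_k=0 .$$

The scales are bounded, and we may assume that they and their ratios converge in $[0,\infty]$. We call $v$ *microscopic* if $\rho^v_k\to0$. Otherwise $v$ is *macroscopic*, and we take $\rho^v_k=1$ and $x^v_k=0$. Under rescaling, the coefficients are multiplied by positive powers of $\rho^v_k$, so microscopic bubbles are Willmore surfaces.

On a neck we use cylindrical coordinates $(t,\theta)$. There $o(1)$ denotes a quantity that tends to zero uniformly as $k\to\infty$ and then $\delta\to0$.

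**Lemma 2.2.** *For a suitable direction of $t$, each neck satisfies*
$$|\partial_t\lambda_k-1|+|\partial_\theta\lambda_k|+|\nabla n_k|=o(1).$$
*If $t_k$ lies in a neck and its distance to both ends tends to infinity, then the rescalings of $\Phi_k$ by $e^{-\lambda_k(t_k,0)}$ around $t_k$ subconverge to a simply covered punctured plane.*

*Proof.* By $\varepsilon$-regularity, the rescalings subconverge to a conformal immersion of the whole cylinder into a plane. Its conformal factor is harmonic and has bounded gradient. So the limit is $z\mapsto e^{dz}$ up to a similarity, with $z=t+i\theta$ and $d\in\mathbb Z\setminus\{0\}$.

An annulus which is $C^1$-close to a $|d|$-fold cover of a planar annulus has a double point if $|d|\ge2$. Indeed, the height difference of consecutive sheets has mean zero around a circle. Hence $d=\pm1$. The estimate follows by contradiction, and the sign is constant along the neck by continuity. ∎

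Thus $e^{\lambda_k}$ grows exponentially along each neck. Every edge has a *lower* vertex $v$ and an *upper* vertex $v'$, and
$$\frac{\rho^v_k}{\rho^{v'}_k}\to0,\qquad \operatorname{diam}\Phi_k(\Omega_k(\delta))+\int_{\Omega_k(\delta)}e^{\lambda_k}\,dt\,d\theta=o(1)\,\rho^{v'}_k . \tag{2.4}$$
The node of $v$ is an *end* of $\Phi^v$ of multiplicity one. The node of $v'$ is a *finite node*: near it $\Phi^{v'}$ has finite area and multiplicity one, so its conformal factor is bounded [11, Theorem 3.1].

Macroscopic bubbles have no ends. Since the area is bounded below, at least one of them exists.

**Lemma 2.3.** *If $\Phi^v$ has bounded mean curvature, it extends to a smooth immersion across its finite nodes.*

*Proof.* The equation $\Delta\Phi^v=2He^{2\lambda}n$ gives $\Phi^v\in W^{2,p}$ for all $p<\infty$. So $\Phi^v$ is a $C^1$ immersion and $S\in L^p$. Near the node, $h$ is bounded and, by (2.1), its Laplacian on the punctured disc lies in $L^p$. Hence $h\in W^{2,p}$ on the full disc. Smoothness follows by iterating the two equations. ∎

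## 3 A Liouville theorem for limits of embeddings

**Proposition 3.1.** *Let $E\subset\mathbb S^2$ be finite. Let $\Phi:\mathbb S^2\setminus E\to\mathbb R^3$ be a complete conformal Willmore immersion of finite total curvature whose ends have multiplicity one. Suppose that, on compact subsets of the complement of a finite set $E'\supset E$, it is a smooth limit of embeddings. Then $\Phi$ is an embedding onto a plane, a round sphere or a catenoid.*

This contains Theorem 1.3. Indeed, a surface as in that theorem is conformally a finitely punctured sphere, and its embedded ends have multiplicity one [21].

The proof uses quaternions, with $\mathbb R^3=\operatorname{Im}\mathbb H$. Let $f$ be an immersion with positive orthonormal tangent frame $e_1,e_2$, so that $n=e_1e_2$. For $\mathbb H$-valued $q$, put
$$\mathcal Dq=e_2\partial_1q-e_1\partial_2q,\qquad\text{that is,}\qquad \mathcal Dq\,d\mu=-df\wedge dq .$$
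By Stokes' theorem, $\mathcal D$ is symmetric for the real $L^2$ product. This operator is standard in quaternionic surface theory [5]. Identity (3.3) below is a two-sided form of the spinorial Reilly formula, compare [9].

*Proof.* **Step 1. A closed form.** Here $h=H$, and $\operatorname{div}J=0$ by (A.1). Let $j$ be the rotation of the tangent planes by $\pi/2$. Then
$$\omega=dH+J\circ j$$
is a closed $\mathbb H$-valued one-form. Since $S^\circ$ is symmetric and trace free, $\sum_ie_i\,S^\circ e_i=0$. Using $e_1n=-e_2$ and $e_2n=e_1$, we get
$$e_2\,\omega(e_1)-e_1\,\omega(e_2)=e_2\partial_1H-e_1\partial_2H+e_2n\,\partial_2H+e_1n\,\partial_1H=0 .$$
Thus $d\Phi\wedge\omega=0$. Note that $\omega$ depends only on the oriented image surface, and that it changes sign with the orientation.

**Step 2. Inversion.** We may assume that $0$ is not in the image of $\Phi$. Put $f=\Phi^{-1}=-\Phi/|\Phi|^2$. Each end becomes a punctured Willmore disc of finite total curvature and density one.

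By Kuwert and Schätzle [13, Lemma 3.1], such a disc is a $C^{1,\sigma}$ graph for all $\sigma<1$. Moreover $|S_f|\le C_\epsilon r^{-\epsilon}$ for all $\epsilon>0$, where $r$ is the distance to the puncture. Inverting back gives $|S_\Phi|\le C|\Phi|^{-2+\epsilon}$. Interior estimates for (2.1) then give
$$|\omega|\le C|\Phi|^{-3+\epsilon}. \tag{3.1}$$

The form $\Phi\,\omega$ is closed, because $d\Phi\wedge\omega=0$. Its periods around the ends vanish by (3.1). Hence $\Phi\,\omega=dq$ for some function $q$. From $df=-\Phi^{-1}d\Phi\,\Phi^{-1}$ we obtain $df\wedge dq=0$. So, on the compact $C^{1,\sigma}$ immersed sphere $f$,
$$\mathcal Dq=0\quad\text{away from }E,\qquad |\nabla q|\le Cr^{-1/4}. \tag{3.2}$$

**Step 3. The Cauchy integral.** For an immersion $f$ and a Hölder continuous density $\zeta$, define
$$u[f,\zeta](x)=\frac1{4\pi}\int\frac{f-x}{|f-x|^3}\,n\,\zeta\,d\mu .$$
We use its classical properties [7].

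- Away from the surface it solves $\mathbf i\,\partial_{x_1}u+\mathbf j\,\partial_{x_2}u+\mathbf k\,\partial_{x_3}u=0$. It is therefore harmonic, and it is $O(|x|^{-2})$ at infinity.
- It is bounded by $C\|\zeta\|_{C^{0,1/2}}$, where $C$ depends only on a cover of the surface by $C^{1,\sigma}$ graphs.
- Across each sheet it jumps by $\zeta$, up to a universal sign.

Suppose that $f$ is a smooth embedding near the support of $\zeta$, and that $\zeta$ is smooth. Then $u$ is smooth up to either side of the surface. Let $u_+$ be the trace on the side into which $n$ points, and $u_-$ the other trace. The first order equation gives $\partial_nu_\pm=\mathcal Du_\pm$. By Green's formula and the symmetry of $\mathcal D$,
$$\int_{\mathbb R^3\setminus\operatorname{im}f}|\nabla u|^2=-\int\big\langle\mathcal D(u_+-u_-),\,u_++u_-\big\rangle\,d\mu\le2\,\|\mathcal D\zeta\|_{L^1}\sup|u| . \tag{3.3}$$

**Step 4. The form $\omega$ vanishes.** Let $\chi_s$ be a cutoff function which vanishes within distance $s$ of $E'$ and equals one beyond distance $2s$. By (3.2), the density $\zeta_s=\chi_sq$ satisfies
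$$\|\mathcal D\zeta_s\|_{L^1}\le Cs,\qquad\|\zeta_s\|_{C^{0,1/2}}\le Cs^{-1/2}.$$
Near the support of $\zeta_s$, the map $f$ is a smooth limit of embeddings $f_k$. Apply (3.3) to $u[f_k,\zeta_s]$. As $k\to\infty$, the upper limit of the right-hand side is at most $Cs^{1/2}$. Letting $s\to0$, we conclude that $u[f,q]$ is locally constant off the image of $f$.

Every open subset of $\mathbb S^2\setminus E$ contains a disc $B$ such that each sheet of $f$ near $f(B)$ coincides with $f(B)$ or is disjoint from it. Suppose that $l\ge1$ sheets coincide there. The jump of $u[f,q]$ is the sum of the values of $q$ on these sheets, counted with their orientations. By the last remark of Step 1, its differential is $\pm l\,\Phi\,\omega$. The jump is locally constant, so $\omega=0$ on $B$. By continuity, $\omega\equiv0$.

**Step 5. Conclusion.** We have shown that $dH=0$ and $HS^\circ=0$. If $H\ne0$, then $\Phi$ parametrizes a round sphere.

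Suppose that $H=0$. Two minimal sheets which meet either coincide locally or cross, and crossing is impossible for a limit of embeddings. So $\Phi$ covers a properly embedded minimal surface of finite total curvature. The ends of $\Phi$ have multiplicity one, so this covering extends to an unbranched covering of a closed orientable surface by $\mathbb S^2$. It is therefore trivial. By López and Ros [17], the surface is a plane or a catenoid. ∎

## 4 Estimates on the mean curvature in neck regions

We return to the sequence $\Phi_k$ and set
$$m_k=\max\{1,\|h_k\|_{L^\infty}\},\qquad w_k=h_k/m_k .$$
Then $|w_k|\le1$ and $|H_k|\le Cm_k$. By (2.1),
$$\big|\Delta_{g_k}w_k+|S_k^\circ|^2w_k\big|\le C(1+|H_k|). \tag{4.1}$$

**Lemma 4.1.** *The oscillation of $w_k$ on each neck is $o(1)$. If $m_k$ is bounded, the same holds for $n_k$.*

*Proof.* We drop the index $k$. In cylindrical coordinates, (4.1), Lemma 2.2 and (2.4) give $|\Delta w|=o(1)$. Hence $|\nabla w|\le C$. Bounded harmonic functions on the infinite cylinder are constant, so in fact $|\nabla w|=o(1)$. It remains to control the mean of $w$ over circles.

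Apply (2.2) to the circle $\{t\}\times\mathbb S^1$ with constant vector fields $X$, and divide by $m_k$. By (2.3),
$$\Big|\int_0^{2\pi}\big(n\,\partial_tw+w\,d\Phi(S^\circ\partial_t)\big)\,d\theta\Big|\le C\int_0^{2\pi}e^\lambda\,d\theta .$$
Take the scalar product with $n_*=n(t,0)$. On the circle,
$$1-\langle n,n_*\rangle=\tfrac12|n-n_*|^2,\qquad|\langle d\Phi(S^\circ\partial_t),n_*\rangle|\le|\nabla n|\,|n-n_*|,$$
and $|n-n_*|^2\le C\int_0^{2\pi}|\nabla n|^2d\theta$. Therefore
$$\Big|\frac d{dt}\int_0^{2\pi}w\,d\theta\Big|\le C\int_0^{2\pi}\big(|\nabla n|^2+e^\lambda\big)\,d\theta . \tag{4.2}$$
By Proposition 2.1 and (2.4), the integral of the right-hand side over the neck is $o(1)$. This proves the first claim.

In positively oriented conformal coordinates, $\partial_tn=n\times\partial_\theta n-2H\,\partial_t\Phi$. Also,
$$\int_0^{2\pi}n\times\partial_\theta n\,d\theta=\int_0^{2\pi}(n-n_*)\times\partial_\theta n\,d\theta .$$
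So if $H$ is bounded, (4.2) holds with $n$ in place of $w$. Together with Lemma 2.2, this proves the second claim. ∎

After rescaling to a vertex $v$, the right-hand side of (4.1) is $O(\rho^v_k)$, locally away from the nodes. Hence $w_k\circ\varphi^v_k$ converges in $C^1_{\rm loc}$ to a function $w^v$. By Lemma 4.1, each $w^v$ extends continuously to $\mathbb S_v$, and the values at the two nodes of an edge agree. Moreover,
$$\max_v\max_{\mathbb S_v}|w^v|=\lim_{k\to\infty}\|w_k\|_{L^\infty}. \tag{4.3}$$

## 5 Estimates on the mean curvature in bubble regions

For each vertex put $\tau_v=\lim_k\rho^v_km_k\in[0,\infty]$. After a similarity, we parametrize any catenoid by
$$(\cosh t\cos\theta,\ \cosh t\sin\theta,\ t).$$

**Lemma 5.1.**

1. *If $\tau_v=\infty$, then $w^v=0$.*
2. *If $v$ is microscopic and $0<\tau_v<\infty$, then $w^v$ is constant. The constant is nonzero only if $\Phi^v$ is a round sphere.*
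3. *If $\tau_v=0$, then either $\Phi^v$ is a plane and $w^v$ is constant, or $\Phi^v$ is a catenoid and $w^v=C_v\tanh t$ for some $C_v\in\mathbb R$.*

*Proof.* The rescaled mean curvature $\rho^v_k(m_kw_k-\gamma_k/2)$ converges to $H^v$. This gives 1.

In the other two cases $v$ is microscopic, and $H^v=\tau_vw^v$ is bounded. So Lemma 2.3 and Proposition 3.1 apply. This gives 2, and in case 3 it shows that $\Phi^v$ is a plane or a catenoid.

In case 3, $w=w^v$ is a bounded solution of $\Delta_gw+|S|^2w=0$, and it extends across the finite nodes. On a plane it is constant. On a catenoid, the Gauss map turns the equation into $\Delta_{\mathbb S^2}w+2w=0$. Hence $w=\langle n,e\rangle$ for some $e\in\mathbb R^3$.

To see that $e$ is vertical, apply (2.2) to a curve near the waist which avoids the nodes. Take for $X$ a rotation field about an axis through the center of the catenoid. After division by $\rho^v_km_k$, the right-hand side is $O(\rho^v_k)$ by (2.3). With $\phi=\langle n,X\rangle$, the limit reads
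$$\int(\phi\,\partial_\nu w-w\,\partial_\nu\phi)\,ds=0 .$$
Both $\phi$ and $w$ solve the Jacobi equation, so we may evaluate this integral on $\{t=0\}$. For the two horizontal axes, up to sign,
$$\phi=(t\operatorname{sech}t+\sinh t)\cos\theta\qquad\text{and}\qquad\phi=(t\operatorname{sech}t+\sinh t)\sin\theta .$$
So $w(0,\cdot)$ is orthogonal to $\cos\theta$ and $\sin\theta$. This means that $e$ is vertical. ∎

Several layers of the surface may converge to the same catenoid, and they may be joined by still smaller necks. The next lemma deals with this.

**Lemma 5.2.** *Let $v$ be a catenoid with $\tau_v=0$. Let $v=v_0,v_1,\dots,v_l=v'$ be a path in the tree which leaves $v$ through a finite node. Suppose that $\rho^{v_i}_k/\rho^v_k\to0$ for $0<i<l$, but not for $i=l$. Then:*

1. *The ratio $\rho^{v'}_k/\rho^v_k$ has a finite limit, and in the rescaling of $v$ the bubble $v'$ is the same catenoid.*
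2. *If $m_k\to\infty$, then $|C_{v'}|=|C_v|$.*

*Proof.* 1. Let $y$ be the image of the finite node. By (2.4), in the rescaling of $v$ the bubbles $v_1,\dots,v_{l-1}$ and the necks between them shrink to $y$.

If $\rho^{v'}_k/\rho^v_k\to\infty$, the last neck passes through the scale $\rho^v_k$. By Lemma 2.2, it converges there to a plane punctured at $y$. Otherwise $\tau_{v'}=0$, and $v'$ gives a plane or a catenoid through $y$.

In both cases we obtain a complete minimal surface which meets $\Phi^v$. Away from finitely many points, the two surfaces are smooth limits of disjoint pieces of an embedded surface. They cannot cross, so they coincide by the maximum principle. In particular, the first case does not occur.

2. Let $\Sigma$ be the catenoid with the images of the nodes of $v$ and $v'$ removed. Over compact connected subsets of $\Sigma$, write the rescaled piece belonging to $v'$ as the normal graph of a function $u_k$ over the piece belonging to $v$. The pieces are disjoint, so we can choose the normal such that $u_k>0$.

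Subtracting the two mean curvatures, and using $\gamma_k/m_k\to0$, we get
$$L_ku_k=2\rho^v_km_k\,(c\tanh t+\epsilon_k),\qquad c=\pm C_{v'}\pm C_v .$$
Here $\epsilon_k\to0$ in $C^1_{\rm loc}$, and the linear operators $L_k$ converge to $L=\Delta_g+|S|^2$.

Fix $y_0\in\Sigma$ and divide by $u_k(y_0)+\rho^v_km_k$. By the Harnack inequality, we obtain a limit $u\ge0$ on $\Sigma$ with
$$Lu=2\kappa c\tanh t,\qquad\kappa\ge0,\qquad u(y_0)+\kappa=1 .$$
If $\kappa=0$, then $u$ is a positive Jacobi field on $\Sigma$. This is impossible, since the catenoid is unstable and finite sets have zero capacity. So $\kappa>0$.

For large $|t|$, the mean $\bar u(t)$ of $u$ over circles satisfies
$$\bar u''+2\operatorname{sech}^2t\;\bar u=2\kappa c\tanh t\,\cosh^2t .$$
If $c\ne0$, then $\bar u''\to-\infty$ on one of the two ends. This contradicts $\bar u\ge0$. Hence $c=0$. ∎

## 6 Opening a neck

Strict inequalities for connected sums go back to Bauer and Kuwert [1]. We insert a catenoid, and we allow its size $a$ to have either sign. For one of the two signs, the sheets cross near the neck.

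**Lemma 6.1.** *Let $\Phi^1,\Phi^2\in\mathcal F$ be smooth immersions near the points $p$ and $q$, respectively. For small $\delta>0$, and all $a\ne0$ which are small in terms of $\delta$, there is a connected sum $\Phi_a\in\mathcal F$ with the following properties. Outside $\delta$-neighborhoods of $p$ and $q$, it agrees with $\Phi^1$ and $\Phi^2$ up to rigid motions. Moreover,*
$$\begin{aligned}\mathcal W(\Phi_a)&=\mathcal W(\Phi^1)+\mathcal W(\Phi^2)-2\pi a\,\big(H^1(p)+H^2(q)\big)+\mathcal R,\\ \mathcal M(\Phi_a)&=\mathcal M(\Phi^1)+\mathcal M(\Phi^2)-2\pi a+\mathcal R,\end{aligned}$$
*and $\mathcal A$ and $\mathcal V$ are additive up to $\mathcal R$. Here $\mathcal R$ denotes terms bounded by $C\delta|a|+C_\delta|a|^{3/2}$. The constants depend only on the local $C^3$ bounds at $p$ and $q$.*

*Proof.* Move $\Phi^1$ so that near $p$ it is the graph of a function $u$ with $u(0)=0$, $\nabla u(0)=0$ and upward normal. Let $r$ be the radial variable. Put
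$$\ell=\chi(r/\delta)\log(r/\delta),$$
where $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Put $\varrho=|a|^{3/4}$.

For $r\ge2\varrho$, replace $u$ by $u+a\ell+a\log(2\delta/|a|)$, and translate the rest of $\Phi^1$ by the same constant. For $|a|\le r\le\varrho$, use the half catenoid $a\operatorname{arcosh}(r/|a|)$. On $\varrho\le r\le2\varrho$, the two functions differ by $u+O(|a|^3/r^2)$. The $i$-th derivatives of this difference are $O(\varrho^{2-i})$ for $i\le2$. Interpolating with a cutoff function therefore gives a graph with bounded mean curvature.

Do the same with $\Phi^2$, and rotate it by $\pi$ about a horizontal axis. The two half catenoids join smoothly and with compatible orientations. The new surface is smooth away from the old branch points, and its conformal structure is unchanged near them. So it has a parametrization in $\mathcal F$.

The region $r\le2\varrho$ contributes $O(\varrho^2)=O(|a|^{3/2})$ to $\mathcal W$, $\mathcal M$ and $\mathcal A$. On $2\varrho\le r\le\delta$ we use the graph formula $2H(u)=\Delta u+B(\nabla u)[D^2u]$, where $B$ vanishes to second order at $0$. Since $|\nabla u|\le Cr$ and $|D^i\ell|\le Cr^{-i}$ for $i=1,2$,
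$$H(u+a\ell)=H(u)+\frac a2\Delta\ell+e,\qquad|e|\le C\Big(|a|+\frac{a^2}{r^2}+\frac{|a|^3}{r^4}\Big).$$
The function $e$ is bounded, and $\int|e|=\mathcal R$. The area element changes by $O(|a|+a^2/r^2)$, whose integral is also $\mathcal R$.

On this region, $\Delta\ell$ is supported in $\{\delta/2\le r\le\delta\}$, is $O(\delta^{-2})$, and has integral $-2\pi$. On its support, $H(u)=H^1(p)+O(\delta)$. So the first sheet changes $\mathcal M$ by $-\pi a+\mathcal R$ and $\mathcal W$ by $-2\pi aH^1(p)+\mathcal R$. The second sheet is treated in the same way.

Finally, we have $\mathcal V=-\int x_3n_3\,d\mu$. Translations do not change the volume of a closed surface. So the change in $\mathcal V$ is at most $C\int|a\ell|+C_\delta\varrho^2=\mathcal R$. ∎

## 7 Proof of main results

*Proof of Theorem 1.1.* **Step 1. The mean curvature is bounded.** Suppose that $m_k\to\infty$ along a subsequence. Call a vertex *extremal* if $\max|w^v|=1$. By (4.3), an extremal vertex exists. Macroscopic vertices are not extremal, by Lemma 5.1.

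Choose a path in the tree from an extremal vertex to a macroscopic one, and let $v$ be the last extremal vertex on it. By Lemma 5.1, $\Phi^v$ is one of the following:

- a round sphere or a plane, with $|w^v|\equiv1$;
- a catenoid, with $\tau_v=0$ and $|C_v|=1$.

If $|w^v|=1$ at the node through which the path leaves $v$, then the next vertex is extremal too. So $v$ is a catenoid, and the path leaves it through a finite node.

The path ends at a macroscopic vertex. It therefore contains a first vertex $v'$ after $v$ whose scale is not negligible compared with $\rho^v_k$. By Lemma 5.2, $v'$ is a catenoid with $|C_{v'}|=1$. Thus $v'$ is extremal, which contradicts the choice of $v$.

Hence $m_k$ is bounded, and so is $\|H_k\|_{L^\infty}$.

**Step 2. The limit.** Now every microscopic vertex has $\tau_v=0$, and so it is a plane or a catenoid. Let $\Phi^1,\dots,\Phi^N$ be the macroscopic bubbles. By Lemma 2.3, they are smooth immersions of $\mathbb S^2$ which solve (1.1). The necks and the microscopic bubbles carry no area in the limit, and $H_k$ and $\Phi_k$ are bounded. This gives the convergence of $\mathcal W,\mathcal A,\mathcal V,\mathcal M$.

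Let $P^i$ be the set of those nodes of $\Phi^i$ beyond which the tree contains a vertex other than a plane. At the remaining nodes no curvature concentrates, by Proposition 2.1. So the convergence is smooth there, by $\varepsilon$-regularity. This proves 1. It also shows that every $P^i$ is nonempty if $N\ge2$.

**Step 3. The neck condition.** Let $p\in P^i$. The edge at $p$ leads down. A plane has exactly one end, so all its other edges lead down as well. By the definition of $P^i$, we can therefore descend from $p$ through planes until we reach a catenoid $v$. We enter $v$ through one of its ends.

Leave $v$ through its other end, and keep ascending until a macroscopic vertex is reached. We claim that all intermediate vertices are planes.

Otherwise, let $\tilde v$ be the first catenoid on the way up, and follow the path backwards from $\tilde v$. It leaves $\tilde v$ through a finite node, descends to $v$, and then ascends through planes to $\Phi^i$. The first vertex whose scale is not negligible compared with that of $\tilde v$ is then a plane or is macroscopic. This contradicts part 1 of Lemma 5.2.

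So we arrive through planes at a node $q$ of some $\Phi^j$. We have $j\ne i$, because the graph is a tree, and $q\in P^j$. By (2.4), $\Phi^i(p)=\Phi^j(q)$.

By Lemmas 4.1 and 5.1, the limits of $n_k$ and $w_k$ are constant along the necks and planes of this path. On the catenoid, both take opposite values at the two ends. Hence $n^i(p)=-n^j(q)$ and
$$H^i(p)+\frac\gamma2=-\Big(H^j(q)+\frac\gamma2\Big),$$
which is (1.3). In particular, $P^1$ is empty if $N=1$. This proves 2 and 3. ∎

*Proof of Theorem 1.2.* By [20, Theorem 1.7], there are $\Phi^1,\dots,\Phi^N\in\mathcal F$ with total area $A_0$ and total volume $V_0$ whose total energy equals (1.4). Each of them is a smooth immersion away from finitely many branch points. There is nothing to prove if $N=1$, so assume $N\ge2$.

We will use the following consequence of Hopf's theorem. If some $\Phi^i$ has constant mean curvature, then it is smooth across its branch points, and its holomorphic Hopf differential vanishes. So it is a branched cover of a round sphere. Replacing a cover of degree $d$ by $d$ copies of that sphere changes none of the four functionals.

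**Step 1. Correcting the constraints.** Let $\mathfrak v=\mathcal V/\mathcal A^{3/2}$, computed from the total volume and area. We claim that $\mathfrak v$ can be changed by any small amount $\sigma$, of either sign, through a continuous deformation which changes the energy and the area by $O(|\sigma|)$. Near any prescribed finite set of regular points, the deformation can be chosen to act only by dilations.

Under a normal variation $\phi$, the first variation of $\log\mathfrak v$ is
$$\int\Big(\frac{3H}{A_0}-\frac1{V_0}\Big)\phi\,d\mu .$$
So the claim is clear unless $H\equiv A_0/(3V_0)$ on all components.

In that case we may assume that the family consists of $N\ge2$ equal round spheres. Dilating two of them by $1+s$ and $1-s$ leaves $\mathcal W$ and $\mathcal M$ unchanged. It changes the area by $O(s^2)$ and multiplies $\mathfrak v$ by $1+3s^2/N+O(s^4)$. On the other hand, a nontrivial volume preserving variation of size $s$, supported in a small disc, decreases $\mathfrak v$ by an amount comparable to $s^2$. It changes the energy and the area by $O(s^2)$. This proves the claim.

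**Step 2. The neck condition holds for all pairs of points.** Let $i\ne j$, and let $p$ and $q$ be regular points of $\Phi^i$ and $\Phi^j$. We claim that
$$H^i(p)+H^j(q)=c_0 . \tag{7.1}$$

Use Lemma 6.1 to join $\Phi^i$ and $\Phi^j$ at $p$ and $q$ with parameter $a$. Attach the other components at further regular points with parameter $a^2$. The result is a single sphere in $\mathcal F$, whose area and volume differ from $A_0$ and $V_0$ by $\mathcal R$.

The construction depends continuously on the components. By Step 1 and the intermediate value theorem, we can restore $\mathfrak v$. A dilation then restores the area. Both corrections change the energy by $\mathcal R$. We obtain a competitor for (1.4) with energy
$$\sum_l\mathcal H_{c_0}(\Phi^l)-2\pi a\,\big(H^i(p)+H^j(q)-c_0\big)+\mathcal R .$$
If (7.1) fails, choose $\delta$ small, and then $a$ small and of the appropriate sign. The energy is then below the infimum, a contradiction.

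**Step 3. Conclusion.** The points in (7.1) are arbitrary, so every $H^i$ is constant. We may thus assume that the family consists of round spheres, with signed radii $r_i=1/H^i$. Step 2 applies to this family as well.

If $N\ge3$, then (7.1) forces all radii to be equal. Whenever they are equal, an $N$-fold branched cover of one sphere is a minimizer in $\mathcal F$. Otherwise $N=2$ and $r_1\ne r_2$, and (1.5) holds.

To count the exceptional values, order the radii so that $r_1>|r_2|$, and write
$$(r_1,r_2)=\sqrt{A_0/4\pi}\,(\cos\vartheta,\sin\vartheta),\qquad|\vartheta|<\pi/4 .$$
The function $\cos^3\vartheta+\sin^3\vartheta$ is strictly increasing for $\vartheta<0$ and strictly decreasing for $\vartheta>0$. So $A_0$ and $V_0$ determine at most two pairs of radii, and hence at most two values of $c_0$. ∎

**Remark 7.1 (Budding occurs).** Let $b(\tau)$ be the least Willmore energy of embedded spheres with $\mathcal A=1$ and $\mathcal M=\tau$. Put $\tau_*=\sqrt{8\pi}$. For $\sqrt{4\pi}<\tau<\tau_*$, the infimum is attained, and $b$ is continuous with $\tau^2\le b(\tau)<8\pi$; see [26] and [27, Section 8].

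For small $d>0$, consider the function
$$b(\tau)+7\tau_*d^{-1}(\tau-\tau_*+2d)^2\qquad\text{on }[\tau_*-3d,\tau_*-d].$$
Since $b$ oscillates by at most $6\tau_*d$ on this interval, the minimum is attained at an interior point. There $b$ has a smooth lower support of bounded slope. Varying the corresponding minimizer gives a smooth upper support, whose slope is the Lagrange multiplier up to sign. The two slopes agree.

As $d\to0$, these minimizers therefore satisfy (1.2). Their limit has $\mathcal W=\mathcal M^2/\mathcal A=8\pi$, so its mean curvature is constant. By Theorem 1.1 and Hopf's theorem, it consists of two equal round spheres, and $\gamma=-2H$.

## Appendix A. Derivation of the conservation law

We identify tangent vectors with their images under $d\Phi$. The Codazzi equation gives $\operatorname{div}S^\circ=\nabla H$. Hence
$$\operatorname{div}(n\,dh)=n\,\Delta_gh-S\nabla H,\qquad\operatorname{div}(h\,d\Phi\circ S^\circ)=S^\circ\nabla H+h\nabla H+h|S^\circ|^2n .$$
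Adding these and using (2.1) and $\Delta_g\Phi=2Hn$, we find
$$\operatorname{div}J=(\gamma H^2+2\alpha H+\beta)\,n+\frac\gamma2\nabla H=\operatorname{div}\Big(\Big(\alpha+\frac\gamma2H\Big)d\Phi\Big)+\beta n . \tag{A.1}$$

Let $X$ be a Killing field, so that $DX$ is constant and skew. Let $e_1,e_2$ be an orthonormal tangent frame, and put $\xi=\sum_i\langle n,DXe_i\rangle e_i$. Since $DX$ is skew and $S$ is symmetric,
$$\operatorname{div}\xi=0,\qquad\sum_i\langle e_i,DXe_i\rangle=0,\qquad\sum_i\langle J(e_i),DXe_i\rangle=\langle\nabla h,\xi\rangle .$$
Together with (A.1), this gives
$$\operatorname{div}\Big(\langle J,X\rangle-h\,\xi-\Big(\alpha+\frac\gamma2H\Big)\langle d\Phi,X\rangle\Big)=\beta\langle n,X\rangle .$$
Integrating over $D$ yields (2.2).
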